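\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\renewcommand{\baselinestretch}{1.15}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\en}{end}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Fac}{Fac}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\Cogen}{Cogen}
\DeclareMathOperator{\Prod}{Prod}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
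\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\fT}{\mathfrak T}
\newcommand{\ft}{\mathfrak t}
\newcommand{\R}{\mathbb R}

\begin{document}

\title{Torsion pairs and large tilting modules over tame algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We parametrize the torsion pairs in the category of finite dimensional modules over an arbitrary tame algebra over an algebraically closed field, and with them the infinite dimensional tilting, cotilting and cosilting modules. The parameters are a real stability condition $\theta$, a set of homogeneous tubes of $\theta$-semistable modules, and a compatible sequence of finite dimensional support $\tau$-tilting modules. This extends the classification of Angeleri H\"ugel and S\'anchez from hereditary algebras to all tame algebras. We also show that every wide subcategory is the direct sum of a family of homogeneous tubes and a category with finitely many simple objects, and that bicompact torsion classes are functorially finite. The proofs rest on an inequality comparing the two defects of a short exact sequence.
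\end{abstract}

The infinite dimensional tilting modules over a tame hereditary algebra were classified by Angeleri H\"ugel and S\'anchez \cite{AS}, after Buan and Krause \cite{BK} had determined the cotilting modules. The answer has three ingredients. A linear form, the defect, cuts the module category into three parts, and every large tilting class respects this cut. Each homogeneous tube in the middle part offers a free choice between two possibilities. What remains is finite combinatorics in the finitely many other tubes. The purpose of this paper is to show that this pattern governs every tame algebra.

\smallskip

The problem is best stated in terms of torsion pairs. Over a finite dimensional algebra $A$, the equivalence classes of cosilting modules correspond to the torsion pairs $(\cT,\cF)$ in $\md A$. The cotilting modules, and by duality the tilting modules on the other side, correspond to the pairs with $A\in\cF$. The functorially finite torsion pairs come from finite dimensional modules and are described by $\tau$-tilting theory \cite{AIR}. We call the remaining ones \emph{large}.

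\smallskip

Beyond the hereditary case, large tilting or cosilting modules have been studied one family at a time: for domestic and tubular concealed canonical algebras by Angeleri H\"ugel and Kussin \cite{AK}, for cluster-tilted algebras of type $\tilde{\mathbb A}$ by Baur and Laking \cite{BL}, and, in the language of torsion classes, for gentle algebras by Chan and Demonet \cite{CD}. All these results start from an explicit description of the indecomposable modules, which is not available for a general tame algebra. In that generality, Plamondon and Yurikusa \cite{PY} proved that the $g$-vector fan is dense, Asai and Iyama \cite{AI} studied the torsion classes defined by a single stability condition, and Schlegel \cite{Sch} studied torsion classes by means of infinite dimensional $\tau$-tilting theory and generic bricks. It is not evident from this work that a large torsion pair has any analogue of the defect attached to it. We will construct one.

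\smallskip

A \emph{weight} is a homomorphism $\theta\colon K_0(\md A)\to\R$. It determines a torsion class $\cT_\theta$ and the wide subcategory $\cW_\theta$ of $\theta$-semistable modules. Let $\fT_\theta$ be the set of simple objects of $\cW_\theta$ that lie in homogeneous tubes, and let $\cE_\theta$ be the extension closure of the other simple objects. By Theorem~B below, the objects of $\cE_\theta$ of Loewy length at most $m$ form the module category of a finite dimensional algebra. A \emph{tower} in $\cE_\theta$ is a compatible choice $Y=(Y_m)$ of support $\tau$-tilting modules over these algebras. Given a tower $Y$ and a subset $\Lambda\subseteq\fT_\theta$, we write $\cT_{(\theta,Y,\Lambda)}$ for the torsion class generated by $\cT_\theta$, the $Y_m$, and $\Lambda$.

\medskip

{\bf Theorem A} (cf.~Theorem \ref{main} and Corollary \ref{order}). {\it Let $A$ be a tame algebra over an algebraically closed field.
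\begin{enumerate}[(1)]
\item Every torsion class in $\md A$ has the form $\cT_{(\theta,Y,\Lambda)}$. The triple can be chosen reduced in the sense of Definition \ref{reduced}, and then it is unique up to equivalence of weights.
\item The class $\cT_{(\theta,Y,\Lambda)}$ is large if and only if $\theta$ lies outside the $g$-vector fan.
\item For every torsion class $\cT$ there are a weight $\theta$ and a total order on the group $K_0(\cW_\theta)$ such that a module belongs to $\cT$ if and only if each of its non-zero quotients $Q$ satisfies
$$\theta(Q)>0,\qquad\text{or}\qquad Q\in\cW_\theta\ \text{ and }\ [Q]>0 .$$
\end{enumerate}}

\medskip

So two numerical conditions, applied one after the other, describe all torsion classes. The second one is already needed for the Kronecker algebra. Over a wild hereditary algebra no number of steps is sufficient, see the Appendix. In the hereditary case, with $\theta$ the defect, $\cW_\theta$ is the category of regular modules. Our second result says that all wide subcategories have a similar shape.

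\medskip

{\bf Theorem B} (cf.~Theorem \ref{semibrick} and Corollary \ref{wide}). {\it Let $A$ be a tame algebra over an algebraically closed field. In every set of pairwise Hom-orthogonal bricks the dimensions are bounded. Every wide subcategory of $\md A$ is the direct sum of a length category with finitely many simple objects and a family of homogeneous tubes.}

\medskip

As in the hereditary case, the set $\Lambda$ decides for each tube whether the cotilting module involves its adic or its Pr\"ufer module (Corollary \ref{pruefer}). We also confirm, for tame algebras, Asai's conjecture \cite{A} that bicompact torsion classes are functorially finite (Corollary \ref{bicompact}). Note that Theorem~A does not compute the category $\cE_\theta$ for a given algebra and weight. We also leave open whether a tower is always determined by one of its terms, cf.~Remark \ref{stationary}.

\smallskip

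Both theorems are derived from one inequality. For a module $X$, consider the function
$$\chi_X(M)=\dim\Hom_A(X,M)-\dim\Hom_A(M,X).$$
If $X\cong\tau X$, then $\chi_X$ is a weight by Auslander's defect formula; such weights appear in work of Domokos \cite{Do}. By Crawley-Boevey's theorem \cite{CB}, this applies to almost all indecomposable modules of each given dimension over a tame algebra. We need a substitute that holds for \emph{all} modules, uniformly in the dimension. It reads
$$|\chi_X(M)-\chi_X(L)-\chi_X(N)|\le 2\sqrt{\dim\Ext^1_A(N,L)\cdot\dim\End_A X}$$
for every short exact sequence $0\to L\to M\to N\to 0$. The proof is a count of parameters in the tradition of Tits, Drozd \cite{Dr} and de la Pe\~na \cite{dlP}. The inequality turns any sequence of big modules with few endomorphisms into a weight, and such a sequence is provided by any object of infinite length in the heart of a torsion pair.

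\medskip

Section 1 collects the results we quote. The inequality is proved in Section 2. In Section 3 we attach a weight to every torsion pair, and Section 4 is devoted to Theorem B. Section 5 contains the classification and its consequences. The Appendix treats the wild case.

\section{Preliminaries}

{\it Throughout,} $k$ is an algebraically closed field and $A$ is a finite dimensional $k$-algebra with $n$ simple modules. Modules are finite dimensional right modules unless stated otherwise, $D$ is the usual duality, and $\tau$ is the Auslander-Reiten translation. We write $|M|$, $\hom(M,N)$, $\ext(M,N)$, $\en(M)$ for the dimensions of $M$, $\Hom_A(M,N)$, $\Ext^1_A(M,N)$, $\End_AM$. \emph{Almost all} means all but finitely many, up to isomorphism.

A \emph{brick} is a module with endomorphism ring $k$, and a \emph{semibrick} is a set of pairwise Hom-orthogonal bricks. A full subcategory is \emph{wide} if it is closed under kernels, cokernels and extensions. Its simple objects form a semibrick. We denote by $\Fac M$ the class of quotients of finite direct sums of copies of $M$, and by $\Filt M$ the class of modules filtered by copies of $M$.

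\medskip

The algebra $A$ is \emph{tame} if, for each $d$, almost all indecomposable modules of dimension $d$ are fibres of finitely many $k[x]$-$A$-bimodules that are free of rank $d$ over $k[x]$. This includes finite representation type. If $A$ is tame, then so is $A^{\rm op}$, and by Drozd's dichotomy \cite{Dr} so is every finite dimensional algebra $A'$ with a fully faithful exact functor $\md A'\to\md A$. Moreover, for each $d$, almost all indecomposable modules of dimension $d$ lie in homogeneous tubes \cite{CB}. We will need the following standard estimate, cf.~\cite{dlP}.

\begin{lem}\label{param}
Let $A$ be tame, and let $Z$ be a closed subvariety of the variety of $A$-module structures on $k^d$. If $Z$ meets every isomorphism class in dimension at most $e$, then $\dim Z\le e+d$.
\end{lem}

\begin{proof}
Forming direct sums of at most $d$ one-parameter families and single modules, we obtain a family of modules over a possibly reducible variety $U$ with $\dim U\le d$ in which every module of dimension $d$ occurs. The pairs $(z,u)\in Z\times U$ giving isomorphic modules form a constructible set. It maps onto $Z$, and its fibres over $U$ have dimension at most $e$.
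\end{proof}

\medskip

We turn to stability in the sense of King \cite{K}. Given a weight $\theta$, let $\cT_\theta$ (respectively, $\overline\cT_\theta$) consist of the modules all of whose non-zero quotients $Q$ satisfy $\theta(Q)>0$ (respectively, $\theta(Q)\ge0$). Define $\cF_\theta$ and $\overline\cF_\theta$ dually, using submodules and the opposite inequalities. Then $(\cT_\theta,\overline\cF_\theta)$ and $(\overline\cT_\theta,\cF_\theta)$ are torsion pairs, and $\cW_\theta=\overline\cT_\theta\cap\overline\cF_\theta$ is wide \cite{BKT}. Two weights are \emph{equivalent} if they have the same $\cT_\theta$ and the same $\cW_\theta$.

We say that $\theta$ \emph{separates} the torsion pair $\ft=(\cT,\cF)$ if $\theta\ge 0$ on $\cT$ and $\theta\le0$ on $\cF$. This means $\cT_\theta\subseteq\cT\subseteq\overline\cT_\theta$. The weights separating $\ft$ form a closed convex cone $\Theta(\ft)\subseteq\R^n$. If $\theta\in\Theta(\ft)$, then a module in $\cT$ or in $\cF$ on which $\theta$ vanishes lies in $\cW_\theta$.

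\begin{lem}[\cite{BKT,AP}]\label{interval}
The assignment $\ft\mapsto\ft\cap\cW_\theta=(\cT\cap\cW_\theta,\cF\cap\cW_\theta)$ is a bijection between the torsion pairs in $\md A$ separated by $\theta$ and the torsion pairs in $\cW_\theta$. The class $\cT$ consists of the modules $M$ having a submodule $M'\in\cT_\theta$ with $M/M'\in\cT\cap\cW_\theta$.
\end{lem}

We identify $K_0(\proj A)$ with the lattice of integral weights via $[P]\mapsto\hom(P,-)$. Write such a weight as $\gamma=[P_0]-[P_1]$, where $P_0$ and $P_1$ have no common summand, and set $\Hom(\gamma)=\Hom_A(P_1,P_0)$. For $f\in\Hom(\gamma)$ and any module $M$,
\begin{equation}\label{index}
\gamma(M)=\dim\Ker\Hom_A(f,M)-\dim\Coker\Hom_A(f,M).
\end{equation}
We denote by $f_X$ the minimal projective presentation of a module $X$ and by $g_X$ its class. The map $\Hom_A(f_X,M)$ has kernel $\Hom_A(X,M)$ and cokernel $D\Hom_A(M,\tau X)$.

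For maps $f,f'$ between projective modules, set
$$E(f,f')=\dim\Coker\Hom_A(f,\Coker f').$$
This is the dimension of $\Hom(f,f'[1])$ in the homotopy category, and it is upper semicontinuous. Let $E(\gamma,\gamma')$ be its minimum on $\Hom(\gamma)\times\Hom(\gamma')$. A map $u$ with $E(u,u)=0$ is \emph{presilting}, and its class is called \emph{rigid}. A presilting $u\in\Hom(\gamma)$ has a dense open orbit. The \emph{$g$-vector fan} is the union of the cones $C(u)$ spanned by the classes of the indecomposable summands of the presilting maps $u$. An integral weight $\gamma$ is \emph{indecomposable} if the general element of $\Hom(\gamma)$ is an indecomposable complex.

\begin{thm}\label{facts}
\begin{enumerate}[(1)]
\item {\rm\cite{DF}} Every integral weight $\gamma$ is, uniquely up to order, a sum of indecomposable weights $\gamma_1,\dots,\gamma_r$ with $E(\gamma_i,\gamma_j)=0$ for $i\ne j$. The general element of $\Hom(\gamma)$ is a direct sum of general elements of the $\Hom(\gamma_i)$. We call the $\gamma_i$ the \emph{summands} of $\gamma$.
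\item {\rm\cite{AI}} Every summand $\gamma_i$ of $\gamma$ satisfies $\cW_\gamma\subseteq\cW_{\gamma_i}$.
\item {\rm\cite{GLS,PY}} If $A$ is tame, then $E(\gamma,\gamma)=0$ for all $\gamma$. If moreover $\gamma$ is indecomposable and not rigid, then the cokernel $Z$ of a general element of $\Hom(\gamma)$ is a brick with $\tau Z\cong Z$.
\item {\rm\cite{J,DIRRT,BST,Y}} Let $u$ be presilting with $m$ non-isomorphic indecomposable summands, and let $\theta$ lie in the relative interior of $C(u)$. Then $\cW_\theta$ consists of the modules $M$ such that $\Hom_A(u,M)$ is bijective, and $\cW_\theta\simeq\md A'$ for a finite dimensional algebra $A'$ with $n-m$ simple modules. A torsion pair $\ft$ separated by $\theta$ is functorially finite if and only if so is $\ft\cap\cW_\theta$.
\end{enumerate}
\end{thm}

The \emph{heart} of a torsion pair $\ft=(\cT,\cF)$ is the abelian category $\cH$ of all complexes $Z\in D^b(\md A)$ with $H^0Z\in\cF$, $H^1Z\in\cT$ and no further cohomology \cite{HRS}. It has Grothendieck group $K_0(\md A)$, and $(\cF,\cT[-1])$ is a torsion pair in $\cH$. In particular, $\cF$ is closed under quotients in $\cH$. A map between modules in $\cF$ is an epimorphism in $\cH$ if and only if its cokernel in $\md A$ lies in $\cT$.

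\begin{thm}[\cite{AIR,KY,BY}]\label{ff}
The following statements are equivalent for a torsion pair $\ft=(\cT,\cF)$ in $\md A$.
\begin{enumerate}[(1)]
\item $\ft$ is functorially finite.
\item $\cT=\Fac Y$ for a (unique) basic support $\tau$-tilting module $Y$.
\item Every object of the heart of $\ft$ has finite length.
\end{enumerate}
In this case $\Theta(\ft)$ is a maximal cone of the $g$-vector fan.
\end{thm}

Let $\cW$ be a wide subcategory. Given a finite set of simple objects of $\cW$ and an integer $m\ge1$, consider the objects of $\cW$ with composition factors in this set and Loewy length at most $m$, both taken in $\cW$. We call this subcategory a \emph{truncation} of $\cW$. It is closed under subobjects and quotients in $\cW$, so torsion pairs restrict to it. It is equivalent to the module category of a finite dimensional algebra \cite{G}. Any finite set of objects of $\cW$ lies in a truncation.

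\medskip

Finally, we recall the link with infinite dimensional modules. The assignment $C\mapsto\cF=\Cogen C\cap\md A$ is a bijection between equivalence classes of cosilting modules and torsion pairs in $\md A$ \cite{BZ,ZW}. The cotilting modules (of injective dimension at most one) correspond to the pairs with $A\in\cF$ \cite{BK}. Duality gives a bijection between the equivalence classes of tilting left modules and of cotilting right modules \cite{BH,AHT}. The modules that are not equivalent to finite dimensional ones correspond to the large torsion pairs.

\section{Counting parameters}

{\it From now on, up to the Appendix, $A$ is tame.} Let
$$\eta\colon\quad 0\to L\to M\to N\to 0$$
be a short exact sequence. The dimensions of its two defects at a module $X$ are
\begin{align*}
d^\eta(X)&=\dim\Coker(\Hom_A(M,X)\to\Hom_A(L,X)),\\
d_\eta(X)&=\dim\Coker(\Hom_A(X,M)\to\Hom_A(X,N)).
\end{align*}
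Auslander's formula \cite[IV.4.1]{ARS} says $d_\eta(X)=d^\eta(\tau X)$. We are going to compare the two defects at the \emph{same} module. With $\chi_X(M)=\hom(X,M)-\hom(M,X)$, the long exact sequences give
$$e_\eta(X):=d^\eta(X)-d_\eta(X)=\chi_X(M)-\chi_X(L)-\chi_X(N).$$

\begin{thm}\label{defect}
For every short exact sequence $\eta$ as above and every module $X$,
$$|e_\eta(X)|\le 2\sqrt{\ext(N,L)\,\en(X)}.$$
\end{thm}

\begin{proof}
Set $c=\ext(N,L)$. Duality exchanges the two defects and preserves $c$ and $\en(X)$, so it is enough to bound $e_\eta(X)$ from above. Fix integers $l,m\ge1$. Let $V$ be the image of the connecting map $\Hom_A(L^m,X^l)\to\Ext^1_A(N^m,X^l)$ of the sequence $\eta^m$. Then $\dim V=lm\,d^\eta(X)$. Every element of $V$ is represented by a pushout
$$0\to X^l\stackrel{i}{\to}Y\stackrel{p}{\to}N^m\to0$$
of $\eta^m$. In particular, the map $M^m\to N^m$ factors through $p$.

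\underline{Step 1:} We claim that the kernel of
$$\alpha=i_*p^*\colon\Ext^1_A(N^m,X^l)\to\Ext^1_A(Y,X^l)\to\Ext^1_A(Y,Y)$$
has dimension at most
$$e=l^2\en(X)+lm\,d_\eta(X)+m^2c.$$
The kernel of $p^*$ is a quotient of $\End_A(X^l)$, which accounts for the first term. The kernel of $i_*$ is isomorphic to the cokernel of $\Hom_A(Y,Y)\to\Hom_A(Y,N^m)$. A map $Y\to N^m$ that factors through $M^m$ also factors through $p$. Hence $\dim\Ker i_*\le m\,d_\eta(Y)$.

Now the functor $\delta=\Coker(\Hom_A(-,M)\to\Hom_A(-,N))$ is a subfunctor of $\Ext^1_A(-,L)$. So the kernel of the restriction map $\delta(Y)\to\delta(X^l)$ lies in the image of $\Ext^1_A(N^m,L)$. Thus $d_\eta(Y)\le l\,d_\eta(X)+mc$, and the claim follows.

\underline{Step 2:} Choose cocycles representing the elements of $V$, depending linearly on the element. Using them as off-diagonal blocks, we identify $V$ with an affine subspace $Z$ of the variety of module structures on the vector space $X^l\oplus N^m$. At a point $Y\in Z$, the tangent vector $\xi\in V$ is a cocycle of $Y$ with class $\alpha(\xi)\in\Ext^1_A(Y,Y)$.

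The tangent space at $Y$ to the isomorphism class of $Y$ consists of the coboundaries. Indeed, the orbit map is separable, because the stabilizer is open in $\End_AY$. So the tangent space at $Y$ to the intersection of $Z$ with this class is contained in $\Ker\alpha$. By Step~1, $Z$ meets every isomorphism class in dimension at most $e$.

\underline{Step 3:} Lemma \ref{param} yields $lm\,d^\eta(X)\le e+l|X|+m|N|$. Replace $(l,m)$ by $(tl,tm)$, divide by $t^2lm$, and let $t\to\infty$. We obtain
$$e_\eta(X)\le\frac lm\,\en(X)+\frac ml\,c.$$
The infimum of the right hand side over all $l,m$ is $2\sqrt{c\,\en(X)}$.
\end{proof}

\begin{cor}\label{limit}
Let $X_1,X_2,\dots$ be non-zero modules with $\en(X_i)/|X_i|^2\to0$. After passing to a subsequence, the limit
$$\theta(M)=\lim_{i\to\infty}\frac{\chi_{X_i}(M)}{|X_i|}$$
exists for every module $M$ and defines a weight.
\end{cor}

\begin{proof}
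For a simple module $S$ we have $|\chi_{X_i}(S)|\le|X_i|$, so we can pass to a subsequence along which the limit exists for the $n$ simple modules. By Theorem \ref{defect}, $e_\eta(X_i)/|X_i|\to0$ for every $\eta$. Induction on the length shows that the limit exists for all $M$, and it is additive on short exact sequences.
\end{proof}

\section{Separating torsion pairs}

In this section we apply Corollary \ref{limit} to the quotients of an object of infinite length in a heart. We first have to show that their dimensions are unbounded. This part does not use tameness.

\begin{lem}\label{chain}
Let $(\cT,\cF)$ be a torsion pair in $\md A'$, for any finite dimensional algebra $A'$, and let $\cH$ be its heart. For every $b\ge0$ there is a number $N(b)$ with the following property: if $Q_0\to Q_1\to\dots\to Q_N$ are non-invertible epimorphisms in $\cH$ between modules $Q_i\in\cF$ of length at most $b$, then $N\le N(b)$.
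\end{lem}

\begin{proof}
Set $N(0)=0$. For $b>0$ set $s=N(b-1)+1$, and consider the composition $u\colon Q_a\to Q_{a+s}$ of $s$ consecutive maps.

Suppose that $u$ is not in the radical of $\md A'$. Then there are an indecomposable module $X$ and maps $X\to Q_a$ and $Q_{a+s}\to X$ whose composition with $u$ is the identity. For $a\le i\le a+s$, the induced maps $X\to Q_i\to X$ give decompositions $Q_i=X\oplus Q_i'$ that are respected by the maps of the chain, and these maps are the identity on $X$. So the $Q'_i$ form a chain of $s$ non-invertible epimorphisms in $\cH$ between modules of length at most $b-1$. This contradicts the choice of $s$.

Hence $u$ is in the radical. By the Harada-Sai Lemma \cite[VI.1.3]{ARS}, a composition of $2^b$ radical maps between modules of length at most $b$ vanishes. If $N>2^bs$, then the epimorphism $Q_0\to Q_{2^bs}$ is zero, so $Q_{2^bs}=0$ and the next map is invertible. This is impossible, so we can take $N(b)=2^bs$.
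\end{proof}

\begin{prop}\label{key}
Let $\ft=(\cT,\cF)$ be a torsion pair in $\md A$. Let $\cC\subseteq\md A$ be a full exact abelian subcategory which is equivalent to the module category of a finite dimensional algebra. Assume that $\ft\cap\cC$ is a torsion pair in $\cC$ which is not functorially finite. Then some weight in $\Theta(\ft)$ does not vanish on $\cC$.
\end{prop}

\begin{proof}
By Theorem \ref{ff}, the heart $\cH$ of $\ft\cap\cC$ contains an object of infinite length. Hence so does $\cF\cap\cC$ or $(\cT\cap\cC)[-1]$. Passing to $A^{\rm op}$ and to the pair $(D\cF,D\cT)$ replaces $\cH$ by its opposite and exchanges these two classes. Moreover, $\theta$ separates $(D\cF,D\cT)$ if and only if $-\theta\circ D$ separates $\ft$. So we may assume that some $W\in\cF\cap\cC$ has infinite length in $\cH$.

There are arbitrarily long chains of non-invertible epimorphisms in $\cH$ starting at $W$, and their terms lie in $\cF\cap\cC$. By Lemma \ref{chain} we find maps
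$$W\to X_i\qquad\text{with}\quad X_i\in\cF\cap\cC,\quad\Coker(W\to X_i)\in\cT,\quad|X_i|\to\infty.$$
For every $F\in\cF$, the map $\Hom_A(X_i,F)\to\Hom_A(W,F)$ is injective, because the cokernel of $W\to X_i$ is torsion. Thus
\begin{equation}\label{bounded}
\hom(X_i,F)\le\hom(W,F)\qquad\text{for all } F\in\cF .
\end{equation}
Taking $F=X_i$ we get $\en(X_i)\le|W|\,|X_i|$. So Corollary \ref{limit} provides a weight $\theta$.

For $T\in\cT$ we have $\hom(T,X_i)=0$, hence $\theta(T)\ge0$. For $F\in\cF$ we infer from \eqref{bounded} that
$$\theta(F)=-\lim_{i\to\infty}\frac{\hom(F,X_i)}{|X_i|}\le0.$$
Therefore $\theta\in\Theta(\ft)$.

Finally, let $S$ be the direct sum of the simple objects of $\cC$ that lie in $\cF$. The socle of $X_i$ in $\cC$ is a sum of at most $\hom(S,X_i)$ simple objects, and $X_i$ embeds in the injective envelope of this socle in $\cC$. If $c$ bounds the dimensions of the indecomposable injective objects of $\cC$, then $|X_i|\le c\hom(S,X_i)$. Hence $\theta(S)\le-1/c<0$.
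\end{proof}

Taking $\cC=\md A$, we see that every large torsion pair is separated by a non-zero weight. The next result says that a general separating weight leaves only functorially finite data.

\begin{thm}\label{local}
Let $\ft$ be a torsion pair in $\md A$, and let $\theta$ lie in the relative interior of $\Theta(\ft)$.
\begin{enumerate}[(1)]
\item Every weight in $\Theta(\ft)$ vanishes on $\cW_\theta$.
\item The restriction of $\ft$ to any truncation of $\cW_\theta$ is functorially finite.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $\theta'\in\Theta(\ft)$. Then $\theta-\varepsilon\theta'\in\Theta(\ft)$ for some $\varepsilon>0$. For $T\in\cT\cap\cW_\theta$ we obtain $\theta'(T)\ge0$ and $-\varepsilon\theta'(T)\ge0$, so $\theta'(T)=0$. In the same way, $\theta'$ vanishes on $\cF\cap\cW_\theta$. By Lemma \ref{interval}, every object of $\cW_\theta$ is an extension of objects from these two classes.

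(2) follows from (1) and Proposition \ref{key}.
\end{proof}

\section{Decomposing wide subcategories}

We now apply Theorem \ref{defect} to direct sums of orthogonal bricks.

\begin{lem}\label{almost}
Let $\cS$ be a semibrick.
\begin{enumerate}[(1)]
\item For each short exact sequence $\eta$ we have $e_\eta(B)=0$ for almost all $B\in\cS$.
\item For each module $M$ we have $g_B(M)=\chi_B(M)$ for almost all $B\in\cS$.
\item There is a cofinite subset $\cS_0\subseteq\cS$ such that, for all $B\in\cS_0$, we have $f_B\in\Hom(g_B)$ and $E(f_B,f_B)=1$, and $\Hom_A(f_B,B')$ is bijective for every $B'\in\cS\setminus\{B\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $\eta$ as $0\to L\to M\to N\to0$. Let $X$ be the direct sum of $s$ distinct members of $\cS$ on which the integer $e_\eta$ is non-zero and of the same sign. Then $|e_\eta(X)|\ge s$ and $\en(X)=s$. Theorem \ref{defect} gives $s\le4\ext(N,L)$.

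(2) First let $M=S$ be simple with injective envelope $I$, and let $\eta$ be the sequence $0\to S\to I\to I/S\to0$. Then $d_\eta(B)=\ext(B,S)$. A map $I\to B$ that does not vanish on $S$ is a split monomorphism, so $d^\eta(B)=\hom(S,B)$ unless $B\cong I$. By (1),
\begin{equation}\label{extsoc}
\ext(B,S)=\hom(S,B)\qquad\text{for almost all }B\in\cS.
\end{equation}
Since $g_B(S)=\hom(B,S)-\ext(B,S)$, this proves the claim for $S$. For arbitrary $M$, apply (1) to the finitely many exact sequences of a composition series of $M$.

(3) Choose finitely many members of $\cS$ whose classes span the same subspace of $K_0(\md A)\otimes\R$ as all of $\cS$. We have $\chi_B(B')=0$ for all $B,B'\in\cS$. So, by (2), almost all $g_B$ vanish on the chosen members, and hence on $\cS$. Let $\cS_0$ consist of those $B$ with this property which are not simple and satisfy \eqref{extsoc} for all simple $S$.

Let $B\in\cS_0$. The multiplicities of the projective cover of $S$ in the two terms of $f_B$ are $\hom(B,S)$ and $\ext(B,S)=\hom(S,B)$. They are not both positive, because $B$ is a non-simple brick. Thus $f_B\in\Hom(g_B)$. For $B'\in\cS$, the kernel and the cokernel of $\Hom_A(f_B,B')$ have the same dimension by \eqref{index}, namely $\hom(B,B')$. This is $1$ for $B'=B$ and $0$ otherwise.
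\end{proof}

\begin{thm}\label{semibrick}
The modules in a semibrick have bounded dimension.
\end{thm}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $\cS$ be a semibrick and choose $\cS_0$ as in Lemma \ref{almost}(3). There are two cases.

(i) Suppose that $g_B$ has a rigid summand for some $B\in\cS_0$, and let $u$ be the corresponding indecomposable presilting map. Let $B'\in\cS\setminus\{B\}$. Since $\Hom_A(f_B,B')$ is bijective, so is $\Hom_A(f,B')$ for general $f\in\Hom(g_B)$. A general $f$ has $u$ as a direct summand, so $\Hom_A(u,B')$ is bijective. By Theorem \ref{facts}(4), $\cS\setminus\{B\}$ is a semibrick in a wide subcategory equivalent to $\md A'$, where $A'$ has $n-1$ simple modules. The algebra $A'$ is tame. By induction, the lengths over $A'$ are bounded, and hence so are the dimensions over $A$.

(ii) Suppose that no $g_B$ with $B\in\cS_0$ has a rigid summand. For general $f\in\Hom(g_B)$, each summand of $g_B$ then contributes at least $1$ to $E(f,f)$, while $E(f,f)\le E(f_B,f_B)=1$. So $g_B$ is indecomposable; it is non-zero because $f_B\in\Hom(g_B)$. For all $B,B'\in\cS_0$ we have $E(g_B,g_{B'})=0$. This follows from Lemma \ref{almost}(3) if $B\neq B'$, and from Theorem \ref{facts}(3) if $B=B'$.

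A non-trivial linear relation between distinct weights of the form $g_B$ could be written as an equality of two sums with positive integer coefficients and no common term. This would contradict the uniqueness in Theorem \ref{facts}(1). Hence the $g_B$ with $B\in\cS_0$ take at most $n$ values. As $f_B\in\Hom(g_B)$, the weight $g_B$ determines the projective cover of $B$, so the dimensions are bounded.
\end{proof}

\begin{cor}\label{wide}
Let $\cW$ be a wide subcategory of $\md A$. Let $\fT$ be the set of its simple objects that lie in homogeneous tubes, and let $\cE$ be the extension closure of the other simple objects. Then $\cE$ has finitely many simple objects, and
$$\cW=\cE\oplus\bigoplus_{B\in\fT}\Filt B .$$
For $B\in\fT$, the indecomposable objects of $\Filt B$ form the tube of $B$.
\end{cor}

\begin{proof}
The simple objects of $\cW$ have bounded dimension by Theorem \ref{semibrick}. So almost all of them lie in homogeneous tubes \cite{CB}.

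Let $B\in\fT$, and let $B'$ be another simple object of $\cW$. As $\tau B\cong B$, the Auslander-Reiten formulas give
$$\ext(B,B')\le\hom(B',B)=0,\qquad\ext(B',B)\le\hom(B,B')=0,\qquad\ext(B,B)=1.$$
Thus $\Filt B$ is a direct summand of $\cW$, and it is a uniserial category with one simple object. Being a brick, $B$ lies at the mouth of its tube. The modules $B[j]$, $j\ge1$, in this tube are indecomposable objects of $\Filt B$ of length $j$, so there are no others.
\end{proof}

\section{Classifying torsion pairs and tilting modules}

For a weight $\theta$, let $\cE_\theta$ and $\fT_\theta$ be given by Corollary \ref{wide} applied to $\cW_\theta$. The objects of $\cE_\theta$ of Loewy length at most $m$ form a truncation $\cE^{(m)}_\theta$ of $\cW_\theta$, which we regard as the module category of a finite dimensional algebra.

\begin{defi}\label{reduced}
A \emph{tower} in $\cE_\theta$ is a sequence $Y=(Y_m)_{m\ge1}$ of basic support $\tau$-tilting objects $Y_m\in\cE_\theta^{(m)}$ such that
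$$\Fac Y_{m+1}\cap\cE_\theta^{(m)}=\Fac Y_m\qquad\text{for all }m,$$
where $\Fac$ is taken in $\cE_\theta$. We set $\Fac Y=\bigcup_m\Fac Y_m$.

A \emph{triple} $(\theta,Y,\Lambda)$ consists of a weight $\theta$, a tower $Y$ in $\cE_\theta$ and a subset $\Lambda\subseteq\fT_\theta$. We denote by $\cT_{(\theta,Y,\Lambda)}$ the class of all modules $M$ having a submodule $M'\in\cT_\theta$ such that
$$M/M'\in\Fac Y\oplus\bigoplus_{B\in\Lambda}\Filt B.$$
The triple is \emph{reduced} if every weight that separates the resulting torsion pair vanishes on $\cW_\theta$.
\end{defi}

\begin{thm}\label{main}
Let $A$ be a tame algebra.
\begin{enumerate}[(1)]
\item For every triple, $\cT_{(\theta,Y,\Lambda)}$ is a torsion class in $\md A$. It is functorially finite if and only if $\theta$ lies in the $g$-vector fan.
\item Every torsion class in $\md A$ equals $\cT_{(\theta,Y,\Lambda)}$ for some reduced triple.
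\item Two reduced triples $(\theta,Y,\Lambda)$ and $(\theta',Y',\Lambda')$ give the same torsion class if and only if $\theta$ and $\theta'$ are equivalent, $Y=Y'$ and $\Lambda=\Lambda'$.
\end{enumerate}
Hence the large cosilting modules are parametrized, up to equivalence, by the reduced triples with $\theta$ outside the $g$-vector fan, taken up to equivalence of weights. The large cotilting right modules, and the large tilting left modules, correspond to those triples for which $A$ is torsion-free.
\end{thm}

\begin{proof}
(1) Every short exact sequence in $\cE_\theta$ lies in some $\cE_\theta^{(m)}$, and $\Fac Y\cap\cE^{(m)}_\theta=\Fac Y_m$ is a torsion class there. So $\Fac Y$ is a torsion class in $\cE_\theta$. By Corollary \ref{wide} and Lemma \ref{interval}, $\cT_{(\theta,Y,\Lambda)}$ is the torsion class of a torsion pair $\ft$ separated by $\theta$.

If $\ft$ is functorially finite, then $\theta\in\Theta(\ft)$ lies in the fan by Theorem \ref{ff}. Conversely, let $\theta$ lie in the fan. By Theorem \ref{facts}(4), the Loewy lengths in $\cW_\theta$ are bounded. Hence $\fT_\theta=\emptyset$ and $\cW_\theta=\cE^{(m)}_\theta$ for some $m$. The torsion class of $\ft\cap\cW_\theta$ is then $\Fac Y_m$, so $\ft$ is functorially finite, again by Theorem \ref{facts}(4).

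(2) Let $\ft=(\cT,\cF)$ be a torsion pair, and choose $\theta$ in the relative interior of $\Theta(\ft)$. By Theorems \ref{local}(2) and \ref{ff}, we have $\cT\cap\cE_\theta^{(m)}=\Fac Y_m$ for a unique basic support $\tau$-tilting object $Y_m$. These objects form a tower $Y$ with $\Fac Y=\cT\cap\cE_\theta$.

For $B\in\fT_\theta$, every non-zero object of $\Filt B$ has $B$ as a quotient, so $\cT\cap\Filt B$ is either zero or all of $\Filt B$. Set $\Lambda=\cT\cap\fT_\theta$. Then $\cT=\cT_{(\theta,Y,\Lambda)}$ by Corollary \ref{wide} and Lemma \ref{interval}. The triple is reduced by Theorem \ref{local}(1).

(3) Suppose that both triples give the torsion pair $\ft=(\cT,\cF)$. Then $\theta'$ separates $\ft$ and vanishes on $\cW_\theta$. Hence $\cT\cap\cW_\theta$ and $\cF\cap\cW_\theta$ are contained in $\cW_{\theta'}$, and so is their extension closure $\cW_\theta$. By symmetry, $\cW_\theta=\cW_{\theta'}$. By Lemma \ref{interval}, $\cT_\theta$ consists of the modules in $\cT$ having no non-zero map to an object of $\cW_\theta$. So $\cT_\theta=\cT_{\theta'}$, and the weights are equivalent. Finally, $Y$ and $\Lambda$ are determined by $\cT\cap\cW_\theta$. The converse is clear.

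The last statements follow from the correspondences recalled at the end of Section~1.
\end{proof}

The data $Y$ and $\Lambda$ can be encoded in a second numerical condition. By a total order on an abelian group we mean one that is compatible with addition.

\begin{cor}\label{order}
A class of modules is a torsion class if and only if there are a weight $\theta$ and a total order on $K_0(\cW_\theta)$ such that the class consists of the modules $M$ with the following property: every non-zero quotient $Q$ of $M$ satisfies $\theta(Q)>0$, or else $Q\in\cW_\theta$ and $[Q]>0$.
\end{cor}

\begin{proof}
Given a total order on $K_0(\cW_\theta)$, let $\cT'$ consist of the objects of $\cW_\theta$ whose non-zero quotients in $\cW_\theta$ have positive class. Let $\cF'$ consist of the objects whose non-zero subobjects have negative class. Then $(\cT',\cF')$ is a torsion pair in $\cW_\theta$: the torsion part of an object is a subobject whose class is maximal. The class described in the statement is the torsion class corresponding to $\cT'$ under Lemma \ref{interval}.

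Conversely, let $\ft=(\cT,\cF)$ be a torsion pair and choose $\theta$ as in Theorem \ref{local}. Suppose that $T\in\cT\cap\cW_\theta$ and $F\in\cF\cap\cW_\theta$ have the same class in $K_0(\cW_\theta)$. They lie in a truncation $\cC$, and they have the same class in $K_0(\cC)$. So the object $F\oplus T[-1]$ in the heart of $\ft\cap\cC$ has class zero. This heart is a length category by Theorems \ref{local} and \ref{ff}, hence $T=F=0$.

It follows that no non-empty sum of elements $[T]$ and $-[F]$, with non-zero $T\in\cT\cap\cW_\theta$ and non-zero $F\in\cF\cap\cW_\theta$, vanishes. As $K_0(\cW_\theta)$ is torsion-free, it has a total order in which all these elements are positive. For this order, $\cT\cap\cW_\theta\subseteq\cT'$ and $\cF\cap\cW_\theta\subseteq\cF'$. So the two torsion pairs in $\cW_\theta$ agree.
\end{proof}

\begin{ex}
Let $A$ be a connected tame hereditary algebra of infinite representation type, and let $\theta$ be the defect. Then $\cW_\theta$ is the category of regular modules, $\fT_\theta$ indexes the homogeneous tubes, and $\cE_\theta$ is the sum of the other tubes. The torsion pairs separated by $\theta$ are those for which the preprojective modules are torsion-free and the preinjective modules are torsion. Their torsion-free classes are the resolving subcategories attached to the large tilting modules in \cite{AS}. The branch module of \cite{AS}, together with the choice of non-homogeneous tubes made there, is recorded in our tower. For the Kronecker algebra, $\cE_\theta=0$, and the large tilting modules correspond to the sets of tubes. Since all simple regular modules have the same class in $K_0(\md A)$, the order in Corollary \ref{order} cannot be chosen on that group.
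\end{ex}

\begin{rem}\label{stationary}
A torsion class is generated by its bricks. So, if the bricks in $\cE_\theta$ have bounded Loewy length, a tower is determined by one of its terms. This holds when $\cE_\theta$ is a sum of tubes. More generally, it holds when $\cE_\theta$ is the category of finite dimensional modules over an algebra that is module-finite over a commutative noetherian local $k$-algebra, since the maximal ideal annihilates all bricks. We do not know whether the bricks in $\cE_\theta$ have bounded Loewy length for every tame algebra.
\end{rem}

Next we show how the set $\Lambda$ appears in the cotilting module. For $B\in\fT_\theta$, let $B[\infty]$ be the \emph{Pr\"ufer module}, the direct limit of the $B[j]$ along the ray. Let $B[-\infty]$ be the \emph{adic module}, their inverse limit along the coray.

\begin{cor}\label{pruefer}
Let $C$ be a cotilting module with torsion class $\cT=\cT_{(\theta,Y,\Lambda)}$, and let $B\in\fT_\theta$. If $B\in\Lambda$, then $B[-\infty]\in\Prod C$. Otherwise $B[\infty]\in\Prod C$.
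\end{cor}

\begin{proof}
Let $\cF$ be the torsion-free class. We have ${}^\perp C=\varinjlim\cF$, and this class consists of the modules admitting no non-zero map from $\cT$. Moreover, $\Prod C={}^\perp C\cap({}^\perp C)^\perp$, cf.~\cite{BK}. So a pure-injective module $I$ belongs to $\Prod C$ provided that $\Hom_A(\cT,I)=0$ and $\Ext^1_A(\cF,I)=0$.

The category $\Filt B$ is equivalent to the category of finite dimensional nilpotent $k[x]$-modules. The module $B[\infty]$ is artinian over $k[x]$, and $B[-\infty]$ is a dual module, so both are pure-injective. We will use $\ext(M,B[j])\le\hom(B[j],M)$, which holds because $\tau B[j]\cong B[j]$.

Let $B\notin\Lambda$. Then all $B[j]$ lie in $\cF$, so $\Hom_A(\cT,B[\infty])=0$. A module $F\in\cF$ has a submodule $F_0\in\cW_\theta$ with $F/F_0\in\cF_\theta$. We have $\Hom_A(B[j],F/F_0)=0$, hence $\Ext^1_A(F/F_0,B[j])=0$. By Corollary \ref{wide}, only the component of $F_0$ in $\Filt B$ contributes to $\Ext^1_A(F_0,B[j])$, and each such extension splits after pushing out far enough along the ray. Passing to the direct limit gives $\Ext^1_A(F,B[\infty])=0$.

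Let $B\in\Lambda$. Then all $B[j]$ lie in $\cT$, so $\Ext^1_A(F,B[j])=0$ for $F\in\cF$. As the spaces $\Hom_A(F,B[j])$ are finite dimensional, this passes to the inverse limit. For $T\in\cT$, let $T_0$ be the component in $\Filt B$ of the largest quotient of $T$ in $\cW_\theta$. Then $\Hom_A(T,B[-\infty])=\varprojlim\Hom_A(T_0,B[j])$. This vanishes, because there is no non-zero map from a nilpotent $k[x]$-module to $k[[x]]$.
\end{proof}

Following Asai \cite{A}, a torsion pair is \emph{bicompact} if its torsion class is generated by one module and its torsion-free class is cogenerated by one module. Functorially finite torsion pairs have this property, and Asai conjectured the converse.

\begin{cor}\label{bicompact}
Over a tame algebra, every bicompact torsion pair is functorially finite.
\end{cor}

\begin{proof}
Let $T$ generate and $F$ cogenerate the torsion pair $\ft$. The cone $\Theta(\ft)$ is defined by the conditions $\theta\ge0$ on the quotients of $T$ and $\theta\le0$ on the submodules of $F$. These are finitely many integral inequalities, so the relative interior contains an integral weight $\theta$. By Theorem \ref{main}(1) and the proof of Theorem \ref{main}(2), it suffices to show that $\theta$ lies in the $g$-vector fan.

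A torsion simple object of $\cW_\theta$ receives a non-zero map from $T$, so it is a composition factor in $\cW_\theta$ of the largest quotient of $T$ in $\cW_\theta$. The dual statement holds for the torsion-free simple objects. Hence $\cW_\theta$ has only finitely many simple objects.

Suppose that $\theta$ is not in the fan. Then it has a non-rigid summand $\gamma$, and $E(\theta,\gamma)=E(\gamma,\theta)=0$ by Theorem \ref{facts}(1) and (3). Take a general pair $(f,f')\in\Hom(\theta)\times\Hom(\gamma)$. Then $Z=\Coker f'$ is a brick with $\tau Z\cong Z$ and $f'=f_Z$. Infinitely many $Z$ arise in this way, since $\Hom(\gamma)$ has no dense orbit.

The map $\Hom_A(f,Z)$ is surjective because $E(f,f')=0$. It is injective because
$$\hom(\Coker f,Z)=\hom(\Coker f,\tau Z)=E(f',f)=0.$$
Surjectivity passes to the quotients of $Z$ and injectivity to its submodules, so $Z\in\cW_\theta$ by \eqref{index}. For a proper non-zero submodule $Z'\subset Z$ we have $\gamma(Z')=\hom(Z,Z')-\hom(Z',Z)<0$. Thus $Z'\notin\cW_\theta$ by Theorem \ref{facts}(2). So all these $Z$ are simple objects of $\cW_\theta$, a contradiction.
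\end{proof}

\section{Appendix: The wild case}

We finally show that the numerical description breaks down for wild hereditary algebras, however often it is iterated. Let $K$ be the path algebra of the quiver with three arrows $a,b,c\colon1\to2$.

\begin{prop}
Let $A$ be an algebra with a fully faithful exact functor $\md K\to\md A$, and regard $\md K$ as a subcategory of $\md A$. There is a torsion pair $\ft$ in $\md A$ with the following property. If $\cW$ is a wide subcategory containing $\md K$, and $\theta$ is a homomorphism from $K_0(\cW)$ to a totally ordered abelian group which is non-negative on the torsion objects and non-positive on the torsion-free objects of $\cW$, then all modules in $\md K$ are $\theta$-semistable.
\end{prop}

\begin{proof}
Let $T$ be the representation with spaces $(k,k)$ and maps $a=b=0$, $c=1$. Let $F$ be the representation with spaces $(k^2,k)$, where $a,b$ are the two projections and $c=0$. Then $\Hom(T,F)=0$. Let $\ft$ be the torsion pair in $\md A$ generated by $T$. The module $F$ is torsion-free. The simple $K$-module $S_1$ is a quotient of $T$, hence torsion, and $S_2$ is a submodule of $F$, hence torsion-free.

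In $K_0(\cW)$ we have $[T]=[S_1]+[S_2]$ and $[F]=[T]+[S_1]$. From
$$0\ge\theta(F)=\theta(T)+\theta(S_1)$$
we get $\theta(T)=\theta(S_1)=0$, and then $\theta(S_2)=0$. A torsion or torsion-free object on which $\theta$ vanishes is semistable. So $S_1$ and $S_2$ are semistable, and so are their iterated extensions.
\end{proof}

Thus no iteration of weights separating $\ft$ ever removes $\md K$ from the semistable subcategory. In particular, the torsion class of $\ft$ has no description as in Corollary \ref{order}. Every wild hereditary algebra admits a functor as in the proposition. Hence \emph{a hereditary algebra is tame if and only if all its torsion classes have the form given in Corollary \ref{order}}. This equivalence does not extend to arbitrary algebras, since a local algebra, wild or not, has only two torsion classes.

\renewcommand{\baselinestretch}{1}
\begin{thebibliography}{99}

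\bibitem{AIR} T. Adachi, O. Iyama, I. Reiten, \emph{$\tau$-tilting theory}, Compos. Math. 150 (2014), 415--452.

\bibitem{AHT} L. Angeleri H\"ugel, D. Herbera, J. Trlifaj, \emph{Tilting modules and Gorenstein rings}, Forum Math. 18 (2006), 211--229.

\bibitem{AK} L. Angeleri H\"ugel, D. Kussin, \emph{Tilting and cotilting modules over concealed canonical algebras}, Math. Z. 285 (2017), 821--850.

\bibitem{AS} L. Angeleri H\"ugel, J. S\'anchez, \emph{Tilting modules over tame hereditary algebras}, J. Reine Angew. Math. 682 (2013), 1--48.

\bibitem{A} S. Asai, \emph{Bicompact torsion classes and conjectures on brick infinite algebras}, arXiv:2604.04505.

\bibitem{AI} S. Asai, O. Iyama, \emph{Semistable torsion classes and canonical decompositions in Grothendieck groups}, Proc. Lond. Math. Soc. 129 (2024).

\bibitem{AP} S. Asai, C. Pfeifer, \emph{Wide subcategories and lattices of torsion classes}, Algebr. Represent. Theory 25 (2022), 1611--1629.

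\bibitem{ARS} M. Auslander, I. Reiten, S. O. Smal\o, \emph{Representation theory of Artin algebras}, Cambridge University Press, 1995.

\bibitem{BKT} P. Baumann, J. Kamnitzer, P. Tingley, \emph{Affine Mirkovi\'c-Vilonen polytopes}, Publ. Math. IH\'ES 120 (2014), 113--205.

\bibitem{BL} K. Baur, R. Laking, \emph{Torsion pairs and cosilting in type $\tilde A$}, J. Pure Appl. Algebra 226 (2022).

\bibitem{BH} S. Bazzoni, D. Herbera, \emph{One dimensional tilting modules are of finite type}, Algebr. Represent. Theory 11 (2008), 43--61.

\bibitem{BZ} S. Breaz, J. \v Zemli\v cka, \emph{Torsion classes generated by silting modules}, Ark. Mat. 56 (2018), 15--32.

\bibitem{BST} T. Br\"ustle, D. Smith, H. Treffinger, \emph{Wall and chamber structure for finite-dimensional algebras}, Adv. Math. 354 (2019).

\bibitem{BY} T. Br\"ustle, D. Yang, \emph{Ordered exchange graphs}, in: Advances in representation theory of algebras, Eur. Math. Soc., 2013, 135--193.

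\bibitem{BK} A. B. Buan, H. Krause, \emph{Cotilting modules over tame hereditary algebras}, Pacific J. Math. 211 (2003), 41--59.

\bibitem{CD} A. Chan, L. Demonet, \emph{Classifying torsion classes of gentle algebras}, arXiv:2009.10266.

\bibitem{CB} W. Crawley-Boevey, \emph{On tame algebras and bocses}, Proc. London Math. Soc. 56 (1988), 451--483.

\bibitem{DIRRT} L. Demonet, O. Iyama, N. Reading, I. Reiten, H. Thomas, \emph{Lattice theory of torsion classes: beyond $\tau$-tilting theory}, Trans. Amer. Math. Soc. Ser. B 10 (2023), 542--612.

\bibitem{DF} H. Derksen, J. Fei, \emph{General presentations of algebras}, Adv. Math. 278 (2015), 210--237.

\bibitem{Do} M. Domokos, \emph{Relative invariants for representations of finite dimensional algebras}, Manuscripta Math. 108 (2002), 123--133.

\bibitem{Dr} Yu. A. Drozd, \emph{Tame and wild matrix problems}, in: Representation theory II, Lecture Notes in Math. 832, Springer, 1980, 242--258.

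\bibitem{G} P. Gabriel, \emph{Indecomposable representations II}, Symposia Mathematica XI, Academic Press, 1973, 81--104.

\bibitem{GLS} C. Gei\ss, D. Labardini-Fragoso, J. Schr\"oer, \emph{Schemes of modules over gentle algebras and laminations of surfaces}, Selecta Math. 28 (2022).

\bibitem{HRS} D. Happel, I. Reiten, S. O. Smal\o, \emph{Tilting in abelian categories and quasitilted algebras}, Mem. Amer. Math. Soc. 120 (1996), no. 575.

\bibitem{J} G. Jasso, \emph{Reduction of $\tau$-tilting modules and torsion pairs}, Int. Math. Res. Not. (2015), 7190--7237.

\bibitem{K} A. D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford 45 (1994), 515--530.

\bibitem{KY} S. Koenig, D. Yang, \emph{Silting objects, simple-minded collections, $t$-structures and co-$t$-structures for finite-dimensional algebras}, Doc. Math. 19 (2014), 403--438.

\bibitem{dlP} J. A. de la Pe\~na, \emph{On the dimension of the module-varieties of tame and wild algebras}, Comm. Algebra 19 (1991), 1795--1807.

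\bibitem{PY} P.-G. Plamondon, T. Yurikusa, \emph{Tame algebras have dense $g$-vector fans}, with an appendix by B. Keller, Int. Math. Res. Not. (2023), 2701--2747.

\bibitem{Sch} K. Schlegel, \emph{Infinite $\tau$-tilting theory}, arXiv:2606.23297.

\bibitem{Y} T. Yurikusa, \emph{Wide subcategories are semistable}, Doc. Math. 23 (2018), 35--47.

\bibitem{ZW} P. Zhang, J. Wei, \emph{Cosilting complexes and AIR-cotilting modules}, J. Algebra 491 (2017), 1--31.

\end{thebibliography}

\end{document}
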